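\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\Reg}{Reg}
\newcommand{\N}{\mathrm{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\fra}{\mathfrak{a}}
\newcommand{\frb}{\mathfrak{b}}
\newcommand{\frc}{\mathfrak{c}}
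\newcommand{\frf}{\mathfrak{f}}
\newcommand{\frl}{\mathfrak{l}}
\newcommand{\frm}{\mathfrak{m}}
\newcommand{\frq}{\mathfrak{q}}
\newcommand{\frM}{\mathfrak{M}}
\newcommand{\frP}{\mathfrak{P}}
\newcommand{\frQ}{\mathfrak{Q}}
\newcommand{\bs}{\boldsymbol{\sigma}}
\newcommand{\bphi}{\boldsymbol{\phi}}

\begin{document}

\title[A direct proof of the main conjectures]{A direct proof of the two main conjectures for imaginary quadratic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We give a short proof of the equivariant main conjecture for imaginary quadratic fields. It works for every prime number $p$ and needs no hypothesis on $\mu$-invariants. The main conjecture for a single character, due in this generality to Johnson-Leung and Kings, follows by base change. Kolyvagin's derivative classes and the general theorems on Euler systems are not used. Their place is taken by Cramer's rule and a compactness argument.
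\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

The main conjecture for an imaginary quadratic field $K$ compares elliptic units with class groups in the tower $K(\frf p^\infty)$. Applications to special values of $L$-functions ask for it at every prime $p$, and in two forms: for one character at a time (the $\Lambda$-main-conjecture), and over the Iwasawa algebra $\Omega$ of the whole tower (the $\Omega$-main-conjecture). Here both forms are obtained, unconditionally, from one argument (see \ref{omega-mc} and \ref{lambda-mc}).

The first form is due to Rubin \cite{Ru1}, \cite{Ru2}, with restrictions on $p$. Johnson-Leung and Kings \cite{JLK} removed the restrictions. They take one divisibility from the general theory of Euler systems \cite[2.3.2, 2.3.3]{Ru3} and turn it into an equality with the Tamagawa number conjecture for number fields. A further argument, modelled on \cite{BG}, gives them the second form if a $\mu$-invariant vanishes. By Gillard \cite{Gi} this is so for split $p\nmid 6$. At finite level, the equivariant conjecture was later proved for all split $p$ by Bullach and Hofer \cite{BH}, and for all $p>3$ by Bullach and Burns \cite{BB}, who develop a theory of Kolyvagin and Stark systems for Selmer complexes. For non-split $p\in\{2,3\}$ we know of no earlier unconditional proof of the $\Omega$-main-conjecture.

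Our proof runs as follows. The cohomology is computed by a $d\times(d+1)$ matrix $M$ over $\Omega$, and the elliptic unit is a vector $z$ with $Mz=0$. By Cramer's rule $z=\lambda b$, where $b$ is the vector of maximal minors and $\lambda$ is a fraction. The conjecture says that $\lambda$ is a unit. By the class number formula it suffices that $\lambda$ is integral. This would be automatic if the minors vanished only in codimension two. Near a given height one prime we bring this about by deforming $M$ along tamely ramified characters. The elliptic units of higher conductor deform $z$ at the same time. Setting the new variables to zero multiplies $z$ and $b$ by the same Euler factor, which cancels.

Thus there are no derivative classes, no comparison of finite and singular parts, and no use of the structure theorem for Iwasawa modules. Height one primes containing $p$ need no separate treatment, and neither does $p=2$. We quote only the classical properties of elliptic units, the class number formula, and standard facts from class field theory, Galois cohomology and commutative algebra.

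Several ingredients come from earlier work. The class number formula is applied to a quotient of two zeta functions in \cite{HK} and \cite{JLK}, and its modification at an auxiliary prime is from \cite{Gr}. The vector $b$ is the basic element of \cite{BS}. The integrality of $\lambda$ is the form in which the Euler system bound appears in \cite{BB} and \cite{SK}. Choosing primes with regard to a unit and an ideal class goes back to Thaine, Kolyvagin and Rubin. The compactness argument is the patching of \cite{TW}, applied to Euler systems in \cite{Sw}. Closest in method is Xu \cite{Xu}, who builds on manuscripts of OpenAI and of Fan and Wan (see \S1.7 there). That paper uses a tame extension, a Bockstein map and maximal minors in place of derivative classes. It does so for odd $p$ over the discrete valuation ring at the prime above $p$ of a cyclotomic Iwasawa algebra, and appeals to Rubin's theorem at the other primes. What we add is an argument for all height one primes of the possibly non-normal ring $\Omega$. It uses several auxiliary primes with small but non-zero Euler factors, and the only Bockstein map to be computed is the ideal class of a prime.

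The first two sections collect preliminaries and the facts on elliptic units. The third states the two conjectures. The fourth proves the $\Omega$-main-conjecture, and the fifth deduces the $\Lambda$-main-conjecture.

\section{Preliminaries}

\subsection{General notations}

Let $K\subset\bar K\subset\mathbb C$ be an imaginary quadratic field and $G_K:=\Gal(\bar K/K)$. We write $K(\frm)$ for the ray class field modulo $\frm$ and $\sigma_\fra$ for the Artin symbol, which for a prime $\fra$ is the arithmetic Frobenius. Fix a prime number $p$, a generator of $\Z_p(1)$ and a non-zero ideal $\frf\subset\cO_K$. Let $S$ be the set of primes dividing $p\frf$ and put
$$
X:=\Spec\cO_K[1/p\frf],\qquad \cG=\cG_\frf:=\Gal(K(\frf p^\infty)/K).
$$
The image of $g\in G_K$ in $\cG$ is denoted by $\bar g$. Choose a splitting $\cG=\Delta\times\Gamma$, where $\Delta$ is finite and $\Gamma$ is the Galois group of the $\Z_p^2$-extension of $K$. The decomposition group $D_\frl\subset\cG$ of a prime $\frl$ is infinite, and it is open if $\frl\mid p$ (see \cite[II.1.9]{dS} for split $p$). Let
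$$
\Lambda:=\Z_p[[\Gamma]],\qquad \Omega=\Omega_\frf:=\Z_p[[\cG]]=\Lambda[\Delta].
$$
The ring $\Omega$ is a finite product of reduced Cohen--Macaulay local rings of dimension $3$.

\begin{lemma}\label{nzd}
If $g\in\cG$ has infinite order and $c\in\Z_p$, then $g-c$ is a non-zero-divisor in $\Omega$ and in each $\Omega/p^n$.
\end{lemma}
\begin{proof}
It divides $g^{\#\Delta}-c^{\#\Delta}\in\Lambda\smallsetminus p\Lambda$, and $\Omega$ is free over $\Lambda$.
\end{proof}

This applies to $t_\fra:=\N\fra-\sigma_\fra$ for every ideal $\fra\ne\cO_K$ prime to $p\frf$.

\subsection{Maximal minors and the functor $\Det$}

Let $R$ be a noetherian ring with total quotient ring $Q(R)$, and let $\Det$ be the determinant of \cite{KM}. If $C$ is a perfect complex and $C\otimes Q(R)\simeq Q(R)[-1]$, we regard $\Det_R^{-1}C$ as a submodule of $H^1(C)\otimes Q(R)$.

For a $d\times(d+1)$ matrix $M$ over $R$, let $[M]$ be the complex $R^{d+1}\to R^d$ in degrees $1$ and $2$. Define $b=b(M)\in R^{d+1}$ by $wb=\det\binom{M}{w}$ for all row vectors $w$. Its entries are the signed maximal minors of $M$. They generate the Fitting ideal $I(M)$ of $\coker M$. We have $Mb=0$, and multiplication by the adjugate of $\binom Mw$ gives Cramer's rule
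\begin{equation}\label{cramer}
(wb)\,y=(wy)\,b\qquad\text{for all }y\in\ker M.
\end{equation}
By convention the unit ideal has infinite height.

\begin{lemma}\label{minors}
Let $R$ be Cohen--Macaulay.
\begin{itemize}
\item[a)] Let $I$ be an ideal of height $\ge2$. If $t$ is a non-zero-divisor, then $I$ kills no non-zero element of $R/t$. Hence every $\lambda\in Q(R)$ with $\lambda I\subset R$ lies in $R$.
\item[b)] If $I(M)$ has height $\ge1$, then $\coker M$ is torsion, $b$ is a basis of $\ker M\otimes Q(R)$, and $\Det_R^{-1}[M]=Rb$.
\item[c)] If $I(M)$ has height $\ge2$, then $\ker M=Rb$.
\end{itemize}
\end{lemma}
\begin{proof}
Part a) holds because the associated primes of $R/t$ have height one. In b) the ideal $I(M)$ contains a non-zero-divisor, so there is a row $w$ over $Q(R)$ with $wb=1$. Then $\binom Mw$ has determinant $1$ and maps $b$ to the last basis vector, which gives all three claims. For c), a form of the Hilbert--Burch theorem, write $y\in\ker M$ as $\lambda b$ and apply a) to $I(M)$.
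\end{proof}

\begin{lemma}\label{index}
If $R$ is finite and free over $\Z_p$ and $\coker M$ is finite, then $[\ker M:Rb]=\#\coker M$.
\end{lemma}
\begin{proof}
Choose $w$ such that $\delta:=wb$ is a power of $p$. The matrix $\binom Mw$ is injective. Its determinant over $\Z_p$ is the norm of $\delta$, so its cokernel has order $[R:\delta R]$. This cokernel is an extension of $\coker M$ by $R/w(\ker M)$. As $w$ is injective on $\ker M$, we also have $[R:\delta R]=[R:w(\ker M)]\,[\ker M:Rb]$.
\end{proof}

\subsection{\'Etale cohomology}

A \emph{coefficient ring} is a finite product $B$ of complete noetherian local rings with finite residue fields of characteristic $p$, together with a continuous character $\rho:G_K\to B^*$. We let $G_K$ act on $B(1)$ by $\rho^{-1}$ times the cyclotomic character. For $\Omega$ and its quotients we take $\rho(g)=\bar g$. Then Shapiro's lemma identifies the cohomology of $\Z_p[\Gal(L/K)](1)$ equivariantly with that of $\Z_p(1)$ over $L$.

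Let $T$ be a finite set of primes disjoint from $S$ such that $\rho$ is unramified outside $S\cup T$. With $j:X\smallsetminus T\to X$ the inclusion, put $C_T(B):=R\Gamma(X,j_!B(1))$. There is a triangle
\begin{equation}\label{tri1}
C_T(B)\to R\Gamma(X\smallsetminus T,B(1))\to\bigoplus_{\frq\in T}R\Gamma(K_\frq,B(1)),
\end{equation}
whose boundary maps we call $\partial_\frq$. These complexes are perfect and commute with derived base change in $B$ (\cite[1.6.5]{FK}). If $\rho$ is unramified at $T'\subset T$, restriction to the residue fields gives a triangle
\begin{equation}\label{tri2}
C_T(B)\to C_{T\smallsetminus T'}(B)\to\bigoplus_{\frq\in T'}\Bigl[B\xrightarrow{\ \N\frq\,\rho(\phi_\frq)^{-1}-1\ }B\Bigr],
\end{equation}
which is compatible with \eqref{tri1}. Here $\phi_\frq\in G_K$ is any Frobenius element at $\frq$ and the last complex lies in degrees $0$ and $1$. In degree $1$ the second map evaluates a Galois cochain at $\phi_\frq$.

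\begin{lemma}\label{matrix}
If $T\ne\emptyset$, there is an isomorphism $[M]\simeq C_T(B)$ in the derived category for some $d\times(d+1)$ matrix $M$. If $J$ is an ideal in the radical of $B$, then every such presentation of $C_T(B/J)$ lifts to one of $C_T(B)$.
\end{lemma}
\begin{proof}
We may assume that $B$ is local with residue field $\mathbb F$. The minimal free complex $P$ representing $C_T(B)$ has rank $\dim H^i(C_T(\mathbb F))$ in degree $i$. We use \eqref{tri1}. As $T\neq\emptyset$, the rank is zero for $i\le0$. It is zero for $i\ge3$, because $X\smallsetminus T$ has cohomological $p$-dimension at most $2$ (there is no real place), and because the global $H^2$ maps onto the sum of the local $H^2$ at $T$ (Poitou--Tate, as $S\ne\emptyset$). By Tate's local and global formulas the Euler characteristic is $-1$. For these facts see \cite[VII, VIII]{NSW}. Finally, any finite free complex representing $C_T(B/J)$ is the direct sum of the minimal complex $P/JP$ and of complexes $B/J\xrightarrow{1}B/J$, and these lift.
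\end{proof}

Let $L\subset K(\frf p^\infty)$ be finite over $K$ with group $G$. Let $\cE_{L,T}$ be the group of units of $\cO_L[1/p\frf]$ which are congruent to $1$ at all primes above $T$, and let $\Pic_T(L)$ be the ray class group of $\cO_L[1/p\frf]$ modulo these primes. The Kummer sequence and the computation of the Brauer group give $H^1(C_T(\Z_p[G]))=\cE_{L,T}\otimes\Z_p$ and an exact sequence
\begin{equation}\label{kummer}
0\to\Pic_T(L)\otimes\Z_p\to H^2(C_T(\Z_p[G]))\xrightarrow{\mathrm{inv}}\bigoplus_{w\mid p\frf}\Z_p\xrightarrow{\Sigma}\Z_p\to0 .
\end{equation}
For a prime $\frQ$ of $L$ above $\frq\in T$, the map $\partial_\frq$ followed by $C_T\to C_\emptyset$ induces
\begin{equation}\label{divisor}
L_\frQ^*/p^m=H^1(L_\frQ,\mu_{p^m})\to H^2(\cO_L[1/p\frf],\mu_{p^m}),\quad x\mapsto\pm\,\mathrm{ord}_\frQ(x)\,[\frQ].
\end{equation}
Indeed, this map factors through the cohomology with support in $\frQ$, and the Kummer sequence compares it with $L_\frQ^*\to H^1_\frQ(\mathbb G_m)=\Z\to\Pic_\emptyset(L)$.

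\section{Review of the elliptic units}

Let $\frm$ be divisible by $p$ and such that $\cO_K^*\to(\cO_K/\frm)^*$ is injective. For $\fra\ne\cO_K$ prime to $6\frm$, let ${}_\fra\theta$ be the norm compatible function of \cite[15.4]{Ka} on the elliptic curve $\mathbb C/\frm$. Its divisor is $\N\fra\,(0)$ minus the sum of the $\fra$-torsion points. Put ${}_\fra\zeta_\frm:={}_\fra\theta(1)^{-1}\in K(\frm)^*$. We quote the following classical facts from \cite[II.2.4, II.2.5, II.5.1]{dS} and \cite[15.4, 15.5]{Ka}; see also \cite[Lemma 2.2]{Fl}.

\begin{proposition}\label{units}\
\begin{enumerate}
\item The element ${}_\fra\zeta_\frm$ is a unit outside $p$.
\item For a prime $\frq\nmid\fra$, the norm of ${}_\fra\zeta_{\frm\frq}$ to $K(\frm)$ is ${}_\fra\zeta_\frm$ if $\frq\mid\frm$, and ${}_\fra\zeta_\frm^{\,1-\sigma_\frq^{-1}}$ otherwise.
\item One has ${}_\fra\zeta_\frm^{\,t_\frb}={}_\frb\zeta_\frm^{\,t_\fra}$.
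\item Let $\eta\neq1$ be a character of $\Gal(K(\frm)/K)$ and $L_\frm(\eta,s):=\sum_{(\frb,\frm)=1}\eta(\sigma_\frb)\N\frb^{-s}$. Then $L_\frm(\eta,0)=0$ and, with $\|x\|:=x\bar x$,
$$
\sum_\tau\eta(\tau)\log\|\tau({}_\fra\zeta_\frm)\|=(\N\fra-\eta(\sigma_\fra)^{-1})\,L'_\frm(\eta,0).
$$
\end{enumerate}
\end{proposition}

For $p=2$ it matters that (4) holds with the normalized absolute value $x\bar x$ and not with its square root. By (1) and (2) we get a class
$$
{}_\fra\zeta(\frf):=({}_\fra\zeta_{\frf p^n})_{n\gg0}\in H^1(X,\Omega(1)).
$$
By (3) the element $\zeta(\frf):=t_\fra^{-1}\,{}_\fra\zeta(\frf)$ of $H^1(X,\Omega(1))\otimes Q(\Omega)$ does not depend on $\fra$.

Call $\fra$ \emph{admissible} if it is a prime ideal which does not divide $6p\,\N\frf$ or the discriminant of $K$. We then write $C_\fra$ for $C_{\{\fra\}}$. Let $\cJ_\Omega$ be the kernel of the map $\Omega\to\Z_p$ given by the cyclotomic character. It has height $2$ and contains all $t_\fra$. By Chebotarev's theorem the $t_\fra$ with $\fra$ admissible generate it.

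\begin{lemma}\label{congruence}
If $\fra$ is admissible, then ${}_\fra\zeta(\frf)$ lies in the submodule $H^1(C_\fra(\Omega))$ of $H^1(X,\Omega(1))$. In particular it is locally trivial at $\fra$.
\end{lemma}
\begin{proof}
By \eqref{tri2} and lemma \ref{nzd}, $H^1(C_\fra(\Omega))$ is the kernel of a map $H^1(X,\Omega(1))\to\Omega/t_\fra$. By \ref{units} (3) the image of ${}_\fra\zeta(\frf)$ is killed by $\cJ_\Omega$. So it vanishes by lemma \ref{minors} a).
\end{proof}

\section{Statement of the two main conjectures}

\subsection{The $\Omega$-main-conjecture}

Note that $\cJ_\Omega\zeta(\frf)$ is the module generated by all ${}_\fra\zeta(\frf)$.

\begin{theorem}[Equivariant main conjecture]\label{omega-mc}
Let $p$ be any prime number and $\frf$ any non-zero ideal. Write $H^i:=H^i(\cO_K[1/p\frf],\Omega(1))$. Then
\begin{itemize}
\item[1)] $H^0=0$,
\item[2)] $H^1$ has rank one and $H^1/\cJ_\Omega\zeta(\frf)$ is torsion,
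\item[3)] $H^2$ is torsion,
\item[4)] $\Det_\Omega^{-1}R\Gamma(\cO_K[1/p\frf],\Omega(1))=\Omega\,\zeta(\frf)$ inside $H^1\otimes Q(\Omega)$.
\end{itemize}
\end{theorem}

\subsection{The $\Lambda$-main-conjecture}

Let $\chi$ be a character of finite order of $G_K$ with conductor $\frf$ and values in a number field $E$. Put $\cO_p:=\cO_E\otimes\Z_p$ and $\Lambda_\cO:=\cO_p[[\Gamma]]$. Define
$$
\pi_\chi:\Omega\to\Lambda_\cO,\qquad \delta\gamma\mapsto\chi(\delta\gamma)^{-1}\gamma\quad(\delta\in\Delta,\ \gamma\in\Gamma).
$$
This makes $\Lambda_\cO$ a coefficient ring, whose Galois module is $\Lambda(\chi)(1):=\cO_p(\chi)\otimes\Lambda(1)$. It is extended from $X$ to $\Spec\cO_K[1/p]$ by direct image. Let ${}_\fra\zeta(\chi)$ be the image of ${}_\fra\zeta(\frf)$ under $\pi_\chi$. Under Shapiro's lemma this is the system of corestrictions of the classes ${}_\fra\zeta_{\frf p^n}\otimes\chi$ to the layers of the $\Z_p^2$-extension, as in \cite[3.5]{JLK}. Put $\zeta(\chi):=\pi_\chi(t_\fra)^{-1}{}_\fra\zeta(\chi)$ and $\cJ_\Lambda:=\pi_\chi(\cJ_\Omega)\Lambda_\cO$, so that $\cJ_\Lambda\zeta(\chi)$ is generated by all ${}_\fra\zeta(\chi)$. We will see in section \ref{proof-lambda} that $\pi_\chi(t_\fra)$ is a non-zero-divisor and that $H^1$ is the same over $X$ and over $\cO_K[1/p]$.

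\begin{theorem}[Main conjecture]\label{lambda-mc}
Let $p$ be any prime number. Write $H^i:=H^i(\cO_K[1/p],\Lambda(\chi)(1))$. Then
\begin{itemize}
\item[1)] $H^0=0$,
\item[2)] $H^1$ has rank one and $H^1/\cJ_\Lambda\zeta(\chi)$ is torsion,
\item[3)] $H^2$ is torsion,
\item[4)] $\Det_{\Lambda_\cO}^{-1}R\Gamma(\cO_K[1/p],\Lambda(\chi)(1))=\Lambda_\cO\,\zeta(\chi)$ inside $H^1\otimes Q(\Lambda_\cO)$.
\end{itemize}
In particular $\Det_{\Lambda_\cO}(H^1/\cJ_\Lambda\zeta(\chi))=\Det_{\Lambda_\cO}H^2$ inside $Q(\Lambda_\cO)$.
\end{theorem}

\subsection{Relation to the formulation with $\Div$}\label{div}

In \cite[5.2, 5.7]{JLK} the conjectures say that the map $\kappa:\cJ\zeta\to R\Gamma[1]$ is generically an isomorphism and that $\Div(\kappa)=0$. The first assertion is 1)--3). Outside a closed set of codimension two, $\cJ$ is the unit ideal. There $\Div(\kappa)$ is by definition the divisor by which the two sides of 4) differ. By lemma \ref{minors} a) its vanishing is equivalent to 4). Wherever $H^1/\cJ\zeta$ and $H^2$ are perfect, it means that they have the same determinant. Over the regular ring $\Lambda_\cO$ this gives the last sentence of \ref{lambda-mc}. We prefer the form 4) because $\cJ_\Omega$ has infinite projective dimension when $p$ divides $\#\Delta$.

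\section{Proof of the $\Omega$-main-conjecture}

Choose an admissible $\fra$ and a presentation $[M]\simeq C_\fra(\Omega)$. By lemma \ref{congruence} the class ${}_\fra\zeta(\frf)$ is a vector
$$
z\in\ker M\subset\Omega^{d+1}.
$$
Put $b:=b(M)$. For an $\Omega$-algebra $B$ we write $M_B$, $z_B$, $b_B$ for the images over $B$.

\subsection{Reduction to a divisibility}

Let $F_0\subset K(\frf p^\infty)$ be the fixed field of $\Gamma$. Let $F\subset L$ be the layers of degree $p^{n-1}$ and $p^n$ in its cyclotomic $\Z_p$-extension. We take $n$ so large that no prime above $S$ splits in $L/F$. Put $G:=\Gal(L/K)\simeq\Delta\times\Z/p^n$, let $\nu\in\Z[G]$ be the sum of the elements of $\Gal(L/F)$, and let
$$
B:=\Z_p[G]/\nu\simeq\Z_p[\mu_{p^n}][\Delta].
$$

\begin{proposition}\label{classnumber}
The group $\coker M_B$ is finite, and its order is $[\ker M_B:Bz_B]$.
\end{proposition}
\begin{proof}
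We take $T=\{\fra\}$ and omit it from the notation. Let $h_F$, $h_L$ be the orders of the ray class groups, and let $a$ be the number of primes of $F$ above $S$. The sequence $0\to\Z_p[\Gal(F/K)]\xrightarrow{\nu}\Z_p[G]\to B\to0$ gives
$$
0\to(\cE_L/\cE_F)\otimes\Z_p\to\ker M_B\to H^2_F\xrightarrow{\mathrm{res}}H^2_L\to\coker M_B\to0,
$$
where $H^2_F$ and $H^2_L$ are the groups described by \eqref{kummer}. Restriction multiplies each local invariant by $p$. So its kernel and cokernel are finite, and $\#\coker(\mathrm{res})/\#\ker(\mathrm{res})$ is the $p$-part of $p^{a-1}h_L/h_F$.

By lemma \ref{congruence}, some power $\epsilon$ of the norm to $L$ of ${}_\fra\zeta_{\frf p^m}$ ($m\gg0$), with exponent $c$ prime to $p$, lies in $\cE_L$. Let $\cE'$ be generated by $\cE_F$ and the conjugates of $\epsilon$. It suffices to show
\begin{equation}\label{unitindex}
[\cE_L:\cE']=c'\,p^{a-1}h_L/h_F,\qquad c':=c^{[L:K]-[F:K]}.
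\end{equation}

Let $Y_L$ be the free abelian group on the places of $L$ above $S\cup\{\infty\}$ and $Y_L^0$ its part of degree zero. As $\fra$ is admissible, $\cE_L$ is torsion free. The map $\Log(x):=\sum_w\log\|x\|_w\,w$ makes it a lattice in $Y_L^0\otimes\mathbb R$, whose covolume with respect to $Y^0_L$ is the regulator $\Reg_L$. The class number formula, in the form of \cite[\S1]{Gr}, says that
$$
\prod_{\eta\in\widehat G}(1-\eta(\sigma_\fra)\N\fra^{1-s})L_{p\frf}(\eta,s)
$$
has leading term $\pm h_L\Reg_L\,s^{[L:K]+a-1}$ at $s=0$. The same holds for $F$. Divide the two formulas and apply \ref{units} (4). We find that multiplication by $\sum_{\tau\in G}\log\|\tau\epsilon\|\,\tau^{-1}$ on $\mathbb R[G]/\nu$ has determinant $\pm D$, where
$$
D:=c'\,h_L\Reg_L/(h_F\Reg_F).
$$

Embed $Y_F$ in $Y_L$ by $v\mapsto\sum_{w\mid v}[L_w:F_v]w$. This is compatible with $\Log$. We have $Y_L/Y_F=\Z[G]/\nu\oplus(\Z/p)^a$, and $Y_L^0/Y_F^0$ is the kernel of the degree modulo $p$ on this group. So $Y_L^0/Y_F^0$ maps onto $\Z[G]/\nu$ with kernel of order $p^{a-1}$. The module $\cE'/\cE_F$ is generated over $\Z[G]/\nu$ by $\epsilon$. Hence $\cE'$ is a lattice of covolume $p^{a-1}\Reg_F D$. Division by $\Reg_L$ gives \eqref{unitindex}.
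\end{proof}

Every character of $\Delta$ occurs in $B$. Thus every minimal prime of $\Omega$ lies in the kernel of a map $\Omega\to B\to\bar{\mathbb Q}_p$, and the proposition shows that $I(M)$ has height $\ge1$. By lemma \ref{minors} b) we can write
$$
z=\lambda b,\qquad\lambda\in Q(\Omega).
$$
The same lemma and the triangle \eqref{tri2} for $T=T'=\{\fra\}$ give 1) and 3) of theorem \ref{omega-mc}. They also show that $H^1$ has rank one and that $\Det^{-1}_\Omega R\Gamma(X,\Omega(1))=\Omega\, t_\fra^{-1}b$. Therefore
\begin{equation}\label{lambda}
\Omega\,\zeta(\frf)=\lambda\cdot\Det_\Omega^{-1}R\Gamma(X,\Omega(1)).
\end{equation}
In particular $\lambda\Omega$ does not depend on $\fra$ or $M$.

\begin{corollary}\label{reduction}
Theorem \ref{omega-mc} holds if $z\in\Omega_\frP\, b$ for every prime $\frP\subset\Omega$ of height one.
\end{corollary}
\begin{proof}
The ideal of denominators of $\lambda$ then has height $\ge2$, so $\lambda\in\Omega$ by lemma \ref{minors} a). By \ref{index} and \ref{classnumber} the modules $Bz_B\subset Bb_B\simeq B$ have the same finite index in $\ker M_B$. So $\lambda$ becomes a unit in $B$. The kernel of $\Omega\to B$ lies in the radical, hence $\lambda\in\Omega^*$. Now \eqref{lambda} gives 2) and 4).
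\end{proof}

\subsection{Preliminary reductions}\label{prelim}

Fix a prime $\frP$ of height one. Let $A:=\Omega/\frP$, a complete local domain of dimension $2$, and let $k$ be its field of fractions. We prove $z\in\Omega_\frP b$ by induction on $\#S$.

Suppose first that $D_\frl$ has trivial image in $A^*$ for some $\frl\in S$. Then $A$ is a quotient of $\Z_p[[\cG/D_\frl]]$. Comparing dimensions, we get $\frl\nmid p$ and $p\notin\frP$. Let $\frf'$ be the part of $\frf$ prime to $\frl$ and $\Omega':=\Omega_{\frf'}$. The group $\cG_{\frf'}$ is the quotient of $\cG$ by the finite inertia group at $\frl$, so $\Omega_\frP=\Omega'_\frP$. By \ref{units} (2) the image of $\zeta(\frf)$ over $\Omega'$ is $(1-\sigma_\frl^{-1})\zeta(\frf')$. The localization triangle
$$
R\Gamma(\cO_K[1/p\frf'],\Omega'(1))\to R\Gamma(X,\Omega'(1))\to\bigl[\Omega'\xrightarrow{1-\sigma_\frl^{-1}}\Omega'\bigr],
$$
with last term in degrees $1$ and $2$, shows that $\Det^{-1}$ is multiplied by the same non-zero-divisor. By \eqref{lambda} the claim follows from the one for $\frf'$.

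From now on no $D_\frl$ with $\frl\in S$ has trivial image in $A^*$. As $\cJ_\Omega\not\subset\frP$, we may choose $\fra$ with $t_\fra\notin\frP$. Put
$$
V_1:=\ker M_k,\qquad V_2:=\coker M_k=H^2(X,\Omega(1))\otimes_\Omega k,\qquad r:=\dim V_1 .
$$
Then $\dim V_2=r-1$. If $r=1$, an entry of $b$ is a unit in $\Omega_\frP$ and we are done by \eqref{cramer}. So let $r\ge2$.

Let $\cA_\infty:=\varprojlim_L\Pic_\emptyset(L)\otimes\Z_p$, where $L$ now runs through all finite extensions of $K$ in $K(\frf p^\infty)$. By \eqref{kummer} this is a submodule of $H^2(X,\Omega(1))$. The quotient embeds in $\bigoplus_{\frl\in S}\Z_p[[\cG/D_\frl]]$, which vanishes at $\frP$. Hence \emph{the image of $\cA_\infty$ spans $V_2$}.

\subsection{The choice of Galois elements}

\begin{lemma}\label{tame}
There is a finite Galois extension $K'/K$ with the following property. For each $n$ and almost all primes $\frq$ which split completely in $K'(\mu_{p^{n+2}})$, there is a character $\psi:G_K\to\Z/p^n$ which is unramified outside $\frq$ and surjective on the inertia group at $\frq$.
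\end{lemma}
\begin{proof}
Write the class group of $K$ as a direct sum of cyclic groups of orders $h_j$, generated by ideals $\frc_j$, and let $\frc_j^{h_j}=(c_j)$. Let $K'$ be generated by all $h_j$-th roots of the $c_j$. For $\frq$ as in the statement we have $c_j\equiv e_j^{h_j}\not\equiv0\bmod\frq$ with $e_j\in\cO_K$. The classes of the ideals $e_j^{-1}\frc_j$ split the map from the ray class group modulo $\frq$ to the class group. So the inertia group $(\cO_K/\frq)^*/\cO_K^*$ is a direct factor. It is cyclic, and its order is divisible by $p^n$ because $\#\cO_K^*$ divides $12$.
\end{proof}

Consider the normal subgroups
$$
\cH:=\Gal(\bar K/K'K(\frf p^\infty))\ \subset\ \cH_0:=\Gal(\bar K/K'(\mu_{p^\infty}))
$$
of $G_K$. We attach two vectors to a Galois element. First, represent $[M]\to R\Gamma(X,\Omega(1))$ by a map to the complex of continuous cochains of $\pi_1(X)$. In degree $1$ it sends $y\in\Omega^{d+1}$ to a cochain $g\mapsto u(g)y$. Here $u(g)$ is a row vector over $\Omega$ which depends continuously on $g\in G_K$. Second, the Artin map gives a continuous homomorphism $v:\cH\to\cA_\infty$ whose image has finite index.

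\begin{lemma}\label{choice}
There is $\bs=(\sigma_1,\dots,\sigma_r)\in\cH^r$ such that the $u(\sigma_i)$ give a basis of the dual of $V_1$, and any $r-1$ of the $v(\sigma_i)$ give a basis of $V_2$.
\end{lemma}
\begin{proof}
Let $0\ne y\in V_1$ and let $\ell\ne0$ be a linear form on $V_2$. We claim that the homomorphisms $\sigma\mapsto u(\sigma)y$ and $\sigma\mapsto\ell(v(\sigma))$ on $\cH$ have infinite image. For the second one this holds because $\ell(\cA_\infty)$ is a non-zero $A$-submodule of $k$.

For the first one we may assume $y\in A^{d+1}$. As $t_\fra\ne0$ in $A$, the module $\ker M_A$ injects into $H^1(X,A(1))$ by \eqref{tri2}. So the class of the cocycle $c(g):=u(g)y$ is not torsion. The group $G_K$ acts on $A(1)$ through an infinite group of scalars, since otherwise $A$ would be finite over $\Z_p$. Choose $\gamma\in\Gal(\bar K/K')$ which acts non-trivially. It is central in $G_K/\cH$. If $c$ vanished on $\cH$, we would have $(\gamma-1)c(g)=(g-1)c(\gamma)$ for all $g$, and the class of $c$ would be torsion. Thus $c(\cH)$ is non-zero. It is stable under $G_K$, hence infinite.

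The kernels of these homomorphisms are therefore closed subgroups of Haar measure zero, and finitely many of them do not cover $\cH$. So we can choose the $\sigma_i$ one after the other, with $u(\sigma_i)|_{V_1}$ outside the span of its predecessors and $v(\sigma_i)\in V_2$ outside the span of any $r-2$ or fewer of its predecessors.
\end{proof}

\subsection{Deformation of the matrix and of the elliptic unit}

Put $R:=\Omega[[x_1,\dots,x_r]]$ and $R_n:=R/(\nu_n(x_1),\dots,\nu_n(x_r))$, where
$$
\nu_n(x):=\sum_{0\le i<p^n}(1+x)^i\in(p,x)^n .
$$
We write $(x)$ for the ideal $(x_1,\dots,x_r)$ and $f(0)$ for $f$ modulo $(x)$. Note that $R_n/(x)=\Omega/p^n$. For $\bs\in G_K^r$ let $u(\bs)$ be the matrix with rows $u(\sigma_i)$, and put
$$
M(\bs):=\begin{pmatrix}M&0\\ u(\bs)&\mathrm{diag}(1-\bar\sigma_i^{-1})\end{pmatrix},\qquad e(\bs):=\prod_{i=1}^r(1-\bar\sigma_i^{-1})\in\Omega .
$$
We consider triples $(\bs,W,y)$, where $\bs\in G_K^r$, $W$ is a $(d+r)\times(d+r+1)$ matrix over $R$, and $y\in R^{d+r+1}$. They form a compact metrizable space. Let $y'$ denote the first $d+1$ coordinates of $y$. We want triples with
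\begin{equation}\label{triple}
Wy=0,\qquad W(0)=M(\bs),\qquad y'(0)=e(\bs)\,z .
\end{equation}

We first solve these equations over $R_n$. Let $\frq_1,\dots,\frq_r$ be distinct primes as in lemma \ref{tame} which do not divide $p\frf\,\N\fra$. Choose characters $\psi_i$ as in that lemma and Frobenius elements $\phi_i\in G_K$. Put $T:=\{\fra,\frq_1,\dots,\frq_r\}$ and $\tilde\frf:=\frf\frq_1\cdots\frq_r$. The character
$$
\rho(g):=\bar g\prod_i(1+x_i)^{\psi_i(g)}
$$
makes $R_n$ a coefficient ring and an algebra over $\tilde\Omega:=\Omega_{\tilde\frf}$. As $\N\frq_i\equiv1\bmod p^n$, the triangle \eqref{tri2} with $T'=\{\frq_1,\dots,\frq_r\}$ presents $C_T(\Omega/p^n)$ by the matrix $M(\bphi)$. The map to $C_\fra(\Omega/p^n)$ is the projection to the upper left block. By lemma \ref{matrix} this presentation lifts to a presentation $[W]\simeq C_T(R_n)$.

Consider the image of ${}_\fra\zeta(\tilde\frf)$ in $H^1(X\smallsetminus T,R_n(1))$. It is locally trivial at $\fra$ by lemma \ref{congruence}. It is also locally trivial at $\frq_i$. Indeed, by \ref{units} (1) the class ${}_\fra\zeta(\tilde\frf)$ vanishes on the inertia group at $\frq_i$. So it is locally given by a cocycle with values in the inertia invariants of $\tilde\Omega(1)$. These invariants are the multiples of the sum of the elements of the inertia subgroup of $\cG_{\tilde\frf}$, and in $R_n$ this sum becomes a multiple of $\nu_n(x_i)=0$.

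By \eqref{tri1} our class therefore lifts to a vector $y\in\ker W$. By \ref{units} (2) the vectors $y'(0)$ and $e(\bphi)z$ have the same image under
$$
H^1(C_\fra(\Omega/p^n))\to H^1(X,\Omega/p^n(1))\to H^1(X\smallsetminus T,\Omega/p^n(1)).
$$
The first map is injective by \eqref{tri2} and lemma \ref{nzd}, and the second is an inflation map. So $(\bphi,W,y)$ satisfies \eqref{triple} over $R_n$.

\begin{definition}
A \emph{triple of level $n$} is obtained from such a $(\bphi,W,y)$ by lifting the entries of $W$ and $y$ to $R$ in any way. We denote by $Z$ the compact set of limits of sequences of triples whose levels tend to infinity.
\end{definition}

\begin{proposition}\label{patching}\
\begin{itemize}
\item[a)] Every triple in $Z$ satisfies \eqref{triple}, and every $\bs\in\cH_0^r$ occurs in a triple in $Z$.
\item[b)] Let $(\bs,W,y)\in Z$ with $\bs\in\cH^r$. Let $w_{ij}\in\Omega^d$ be the coefficient of $x_j$ in the first $d$ entries of column $d+1+i$ of $W$. Then the class of $w_{ij}$ in $H^2(X,\Omega(1))$ is zero for $j\ne i$, and it generates $\Omega\,v(\sigma_i)$ for $j=i$.
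\end{itemize}
\end{proposition}
\begin{proof}
a) The first claim follows by continuity, as $\nu_n(x_i)\to0$. By Chebotarev's theorem the Frobenius elements of the primes outside any finite set are dense in $G_K$, and those close to $\cH_0$ fix $K'(\mu_{p^{n+2}})$. So there are triples of level $n\to\infty$ with $\bphi\to\bs$, and a subsequence converges.

b) Submodules of $H^2(X,\Omega(1))$ are closed. It thus suffices to prove the claim in each quotient $H^2(X,\Omega(1))\otimes_\Omega B=H^2(X,B(1))$, where $B=\Z/p^m[\Gal(L/K)]$ and $L\subset K(\frf p^\infty)$ is finite over $K$. Put $B':=B[x_1,\dots,x_r]/(x)^2$, which is a quotient of $R_n$ for $n>m$. Take a triple of level $n>m$ so close to $(\bs,W,y)$ that the two matrices agree over $B'$, and that $\phi_i$ and $\sigma_i$ agree on the Hilbert class field of $L$. Then $\frq_i$ splits completely in $L(\mu_{p^m})$, and the image of $v(\sigma_i)$ is the class of a prime of $L$ above $\frq_i$.

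Let $\beta$ be the connecting map of
$$
0\to\bigoplus_jB(1)x_j\to B'(1)\to B(1)\to0 .
$$
By construction, basis vector number $d+1+i$ represents $\pm\partial_{\frq_i}(1)\in H^1(C_T(B))$, where $1\in H^0(K_{\frq_i},B(1))=B$. We compute $\beta$ of this class in two ways and project to $H^2(X,B(1))$. The matrix $W$ gives $\sum_jw_{ij}x_j$. On the other hand $\beta$ commutes with $\partial_{\frq_i}$ up to sign, and $\beta(1)$ is the local cocycle
$$
g\mapsto\rho(g)^{-1}-1=-\sum_j\psi_j(g)x_j .
$$
So $w_{ij}$ and $\pm\partial_{\frq_i}(\psi_j)$ have the same image. Under Kummer theory the restriction of $\psi_j \bmod p^m$ to $K_{\frq_i}$ is an element of $K_{\frq_i}^*/p^m$. Its valuation is zero for $j\ne i$, where $\psi_j$ is unramified. It is a unit for $j=i$, where $\psi_j$ is totally ramified. The claim now follows from \eqref{divisor}.
\end{proof}

\subsection{End of the proof}

Fix distinct elements $a_1,\dots,a_r\in A$ and consider the continuous map
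$$
R\to A[[s,t]],\qquad x_i\mapsto s+a_it .
$$
Let $J(W)$ be the ideal of $k[[s,t]]$ generated by the image of $I(W)$. We call a triple $(\bs,W,y)$ \emph{generic} if $J(W)$ has finite codimension over $k$.

\begin{lemma}\label{generic}
The generic triples form an open set. It contains all triples in $Z$ whose first component is as in lemma \ref{choice}.
\end{lemma}
\begin{proof}
By Nakayama's lemma, a triple is generic if and only if
$$
\dim_k k[[s,t]]/(J(W)+(s,t)^{m+1})\le m
$$
for some $m$. For fixed $m$ this is a lower bound on the rank of a finite matrix whose entries lie in $A$ and depend continuously on $W$. This is an open condition.

Now let $(\bs,W,y)\in Z$ with $\bs$ as in lemma \ref{choice}, and work over $k[[x_1,\dots,x_r]]$. The last $r$ columns of $W(0)=M(\bs)$ vanish. The first $d+1$ columns are linearly independent, because $u(\bs)$ is injective on $V_1$. So $\coker W(0)$ has dimension $r-1$, and its projection onto $V_2$ is bijective. Dividing by the first $d+1$ columns of $W$, we obtain a presentation of $\coker W$ by an $(r-1)\times r$ matrix. By proposition \ref{patching} b) its $i$-th column is congruent modulo $(x)^2$ to a multiple of $x_iv(\sigma_i)$ by an element of $k^*$.

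Any $r-1$ of the $v(\sigma_i)$ are independent. Hence the Fitting ideal of $\coker W$ is generated by $r$ power series with leading forms $\prod_{j\ne i}x_j$. By Lagrange interpolation the products $\prod_{j\ne i}(s+a_jt)$ are a basis of the forms of degree $r-1$. So $J(W)=(s,t)^{r-1}$.
\end{proof}

Let $\bs$ be as in lemma \ref{choice}. The non-generic triples in $Z$ form a compact set, whose projection to $G_K^r$ is closed and does not contain $\bs$. Since $\Gamma$ has rank two, there is $\gamma\in\cH_0$ such that $\bar\gamma$ has infinite order. The tuples $\bs':=(\sigma_i\gamma^{m!})_i\in\cH_0^r$ tend to $\bs$. For large $m$, proposition \ref{patching} a) therefore provides a \emph{generic} triple $(\bs',W,y)\in Z$. Its Euler factor
$$
e:=e(\bs')=(1-\bar\gamma^{-m!})^r
$$
is a non-zero-divisor by lemma \ref{nzd}.

Let $\frM:=\frP R+(x)$. The local ring $R_\frM$ is Cohen--Macaulay of dimension $r+1$, and the completion of $R_\frM/\frP R_\frM$ is $k[[x_1,\dots,x_r]]$. The ring $k[[s,t]]$ is the quotient of this completion by $r-2$ linear forms, and $\frP\Omega_\frP$ is the radical of a principal ideal. As the triple is generic, it follows that
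$$
\dim R_\frM/I(W)R_\frM\le(r-2)+1 .
$$
Thus $I(W)R_\frM$ has height $\ge2$. By lemma \ref{minors} c) we have $y=f\,b(W)$ with $f\in R_\frM$. Reduce this equation modulo $(x)$ and keep the first $d+1$ coordinates. By \eqref{triple} and the block form of $M(\bs')$ we get
$$
e\,z=\pm f(0)\,e\,b\qquad\text{in }\Omega_\frP^{d+1}.
$$
Cancelling $e$ gives $z\in\Omega_\frP b$. By corollary \ref{reduction} this proves theorem \ref{omega-mc}. \qed

\section{Proof of the $\Lambda$-main-conjecture}\label{proof-lambda}

Let $\frf$ be the conductor of $\chi$. Each factor of $\Lambda_\cO$ is a domain of dimension $3$ which is finite over $\Omega$. So the kernel of the map from $\Omega$ to it is a minimal prime, and $\pi_\chi$ preserves non-zero-divisors. In particular $H^0(X,\Lambda(\chi)(1))$, which is killed by $\pi_\chi(t_\fra)$, vanishes. Base change of theorem \ref{omega-mc} along $\pi_\chi$ now gives the statements 1)--4) of theorem \ref{lambda-mc} with $X$ in place of $\Spec\cO_K[1/p]$.

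The cone of $R\Gamma(\cO_K[1/p],\Lambda(\chi)(1))\to R\Gamma(X,\Lambda(\chi)(1))$ is the sum over the primes $\frl\mid\frf$, $\frl\nmid p$ of the complexes
$$
H^1(I_\frl,\Lambda(\chi)(1))\xrightarrow{\ \phi_\frl-1\ }H^1(I_\frl,\Lambda(\chi)(1))
$$
in degrees $1$ and $2$, where $I_\frl$ is the inertia group. Let $\xi\ne1$ be a generator of $\chi(I_\frl)$. The module in question is the module of coinvariants $\Lambda(\chi)_{I_\frl}=\Lambda_\cO/(\xi-1)$. On it $\phi_\frl$ acts by a root of unity times a non-trivial element of $\Gamma$. So $\phi_\frl-1$ is non-zero modulo every maximal ideal of $\cO_p$, and the map is injective with pseudo-null cokernel.

Passing from $X$ to $\Spec\cO_K[1/p]$ therefore leaves $H^0$ and $H^1$ unchanged, and it changes $H^2$ by a pseudo-null module. Such a module has trivial determinant over the regular ring $\Lambda_\cO$. Together with \ref{div} this proves theorem \ref{lambda-mc}. \qed

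\end{document}
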